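\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\1}{\mathbf 1}
\newcommand{\I}{\mathsf I}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[A subexponential Aaronson--Ambainis bound]{A subexponential bound in the Aaronson--Ambainis conjecture on the discrete cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every polynomial $f:\{-1,1\}^n\to[-1,1]$ of degree $d$ satisfies
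\[
   \max_i\operatorname{Inf}_i(f)\ge \operatorname{Var}(f)^4\,e^{-C\sqrt{d\log(2d)}}.
\]
The Aaronson--Ambainis conjecture predicts a polynomial dependence on $d$. The general bound of Dinur, Friedgut, Kindler and O'Donnell is exponential in $d$. As a consequence, every quantum algorithm making $T$ queries can be simulated on most inputs with $e^{O(\sqrt{T\log T})}$ classical queries. The main tool is an isoperimetric theorem for rare events: a weight with a controlled one-sided boundary has a subcube of small codimension on which its mean is comparable to a weighted hypercontractive norm.
\end{abstract}

\maketitle

\section{Introduction}

Give $\Omega_n=\{-1,1\}^n$ the uniform probability measure. For $f:\Omega_n\to\R$, set
\[
   D_if(x)=\frac{f(x)-f(x^{\oplus i})}{2},\qquad
   \Inf_i(f)=\E(D_if)^2,\qquad
   M(f)=\sum_{i=1}^n\Inf_i(f)^2,
\]
where $x^{\oplus i}$ is $x$ with its $i$th sign reversed. Kahn, Kalai and Linial \cite{KKL} showed that a balanced Boolean function with small influences has a large edge boundary. Talagrand \cite{Talagrand} conjectured a version for the square-root boundary. Its two-sided form was proved by Eldan and Gross \cite{EG}, and its one-sided and colored forms by Eldan, Kindler, Lifshitz and Minzer \cite{EKLM}. Ivanisvili, Xie and Zhang \cite{IXZ} then obtained
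\begin{equation}\label{eq:IXZ}
   \mathsf B(f)\gtrsim\Var(f)\sqrt{\log\bigl(1+1/M(f)\bigr)}
\end{equation}
for a still smaller quantity, the Beckmann boundary $\mathsf B(f)$. Since $\mathsf B(f)\le\frac12\sqrt{\deg f}$ \cite[Proposition~3.4]{IXZ}, it follows that a balanced Boolean function of degree $d$ has $M(f)\ge e^{-O(d)}$.

No inequality like \eqref{eq:IXZ} holds for all functions with values in $[-1,1]$. The function $\tanh(n^{-1/2}\sum_ix_i)$ has variance of order one and a bounded gradient, and its influences are $O(1/n)$. The consequence for the degree does survive, and its true strength is a central open question in the subject. Aaronson and Ambainis \cite{AA} conjectured that
\begin{equation}\label{eq:AA}
   \max_i\Inf_i(f)\ge\left(\frac{\Var(f)}{2d}\right)^{C}
\end{equation}
for every $f:\Omega_n\to[-1,1]$ of degree $d$. They showed that \eqref{eq:AA} would allow every quantum query algorithm to be simulated classically, on most inputs, with polynomial overhead.

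The conjecture is known for Boolean functions, through decision trees \cite{OSSS}. It is also known for multilinear forms with coefficients of equal modulus \cite{Montanaro} and for completely bounded block-multilinear forms \cite{BSW}. Other partial results appear in \cite{Bhattacharya,LZ}. For general bounded polynomials, the best estimate that we know of is
\begin{equation}\label{eq:DFKO}
   \max_i\Inf_i(f)\ge\Var(f)^{O(1)}\,2^{-O(d)},
\end{equation}
which follows from the junta theorem of Dinur, Friedgut, Kindler and O'Donnell \cite{DFKO}; see also \cite{OZ}. The junta theorem itself cannot give more, because the address function of degree $d$ is far from every junta on $2^{d-3}$ variables.

We replace the exponential in \eqref{eq:DFKO} by a subexponential function.

\begin{theorem}[Subexponential influence inequality]\label{thm:main}
There is a universal constant $C$ with the following property. Let $d\ge1$ and let $f:\Omega_n\to[-1,1]$ have degree at most $d$. For every $0<\varepsilon\le1$ there is a set $U\subset[n]$ such that
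\begin{equation}\label{eq:hitting}
   |U|\le\varepsilon^{-3}e^{C\sqrt{d\log(2d)}},
   \qquad
   \sum_{\substack{S\ne\varnothing\\ S\cap U=\varnothing}}\widehat f(S)^2\le\varepsilon.
\end{equation}
Moreover,
\begin{equation}\label{eq:main}
   \max_i\Inf_i(f)\ge\Var(f)^4\,e^{-C\sqrt{d\log(2d)}}.
\end{equation}
\end{theorem}

We do not prove the polynomial bound \eqref{eq:AA}, and we have not optimized the power of the variance.

Here is the outline of the proof. Say that a set of coordinates is an influential coalition if, at a typical point, changing some of its coordinates changes $f$ noticeably. Markov's inequality for polynomials limits the number of disjoint influential coalitions. It is therefore enough to show that every bounded polynomial with substantial variance has one small influential coalition. If all influences were tiny, we could average over that coalition without losing much variance, and repeat too many times.

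To find a coalition, we look at an event of the form $\{|D_if|\ge\delta\}$. This event may be extremely rare, and we need to make it much more likely by fixing few coordinates. We encode it by a weight $w$ and study
\[
   J_\sigma(w)=\max_{\|F\|_2\le1}\E\bigl[w\,|T_{1-\sigma}F|^{q}\bigr],
   \qquad q=1+\frac1{1-\sigma},
\]
where $T_\rho$ is the noise operator. The degree bound gives $J_\sigma(w)\gtrsim e^{-6\sigma d}$, however rare the event is. The exponent $q$ lies strictly inside the hypercontractive range, and the slack has two uses. If a maximizer $F$ has an influential coordinate, then fixing that coordinate increases $J_\sigma$. If it has none, then a bound on the one-sided boundary of $w$ forces $F$ to be nearly constant, and so $\E w\gtrsim J_\sigma(w)$. This argument, given in Section~\ref{sec:subcubes}, produces a coalition of size about $d^{O(1/\sigma)}$ and influence about $e^{-6\sigma d}$. We balance the two in Section~\ref{sec:main-proof}.

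Passing to a subcube to increase a density is a familiar idea. It appears in Bourgain's appendix to \cite{Friedgut}, in Hatami's structure theorem \cite{Hatami}, and in the global hypercontractivity of Keevash, Lifshitz, Long and Minzer \cite{KLLM}. Related subcube structure underlies the recent proofs of Friedgut's DNF conjecture \cite{LM,FM}. Our Theorem~\ref{thm:subcube} concerns events of very small measure, in the spirit of the isoperimetric questions of Kahn and Kalai \cite{KK} and the work of Keller and Lifshitz \cite{KL}. The use of disjoint sensitive blocks to bound the degree is due to Nisan and Szegedy \cite{NS}, and Lovett and Zhang \cite{LZ} developed it for bounded functions in connection with \eqref{eq:AA}.

Section~\ref{sec:consequences} contains the applications. Every bounded polynomial of degree $d$ is close in $L^2$ to a decision tree of depth $e^{O(\sqrt{d\log d})}$. Hence a problem that needs $n^{\Omega(1)}$ classical queries on uniformly random inputs needs $\Omega(\log^2n/\log\log n)$ quantum queries, whereas \eqref{eq:DFKO} gives $\Omega(\log n)$. In Section~\ref{sec:restrictions} we compare the method with random restrictions and discuss the square root.

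\section{Notation and influences of coalitions}\label{sec:notation}

Write $f=\sum_S\widehat f(S)\chi_S$ for the Walsh expansion. We use $L=\sum_iD_i$ and $P_t=e^{-tL}$, and for $\rho=e^{-t}$ we also write $T_\rho=P_t$. Thus $T_\rho\chi_S=\rho^{|S|}\chi_S$. Equivalently, $T_\rho f(x)=\E[f(y)\mid x]$, where the signs $x_iy_i$ are independent with mean $\rho$. We call $y$ a $\rho$-correlated copy of $x$. The operators $D_i$ commute with $T_\rho$, and for $f$ of degree at most $d$,
\begin{equation}\label{eq:poincare}
   \Var(f)\le\sum_i\Inf_i(f)\le d\Var(f).
\end{equation}
A subcube of codimension $m$ is obtained by fixing $m$ coordinates. We regard a restriction to a subcube as a function on the cube of the remaining coordinates. The letter $C$ denotes universal constants, which may change from line to line.

Bonami's two-point inequality \cite{Bonami} states that, for $q\ge2$ and $a,b\in\R$,
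\begin{equation}\label{eq:bonami}
   \frac{|a+b|^q+|a-b|^q}{2}\le\bigl(a^2+(q-1)b^2\bigr)^{q/2}.
\end{equation}
Its tensorized form is $\|T_\rho F\|_q\le\|F\|_2$ for $\rho^2(q-1)\le1$. We also need the reverse Poincar\'e inequality; see \cite[Lemma~2.1]{IVHV} and \cite[Lemma~3.1]{IXZ}.

\begin{lemma}[Reverse Poincar\'e]\label{lem:reverse}
If $|g|\le1$ and $s>0$, then $\sum_j(D_jP_sg(x))^2\le1/(2s)$ for every $x$.
\end{lemma}

\subsection{Coalitions}
Let $x^{\oplus B}$ be the point obtained from $x$ by reversing all signs in $B\subset[n]$. For $S\subset[n]$, define
\[
   \osc_Sf(x)=\max_{B\subset S}\bigl|f(x)-f(x^{\oplus B})\bigr|,
   \qquad
   \I_S(f)=\E\osc_Sf(x).
\]
For Boolean $f$, the number $\I_S(f)/2$ is the usual influence of the coalition $S$.

\begin{lemma}[Packing of coalitions]\label{lem:packing}
Let $f:\Omega_n\to[-1,1]$ have degree at most $d$. If $S_1,\dots,S_N$ are disjoint, then $\sum_k\osc_{S_k}f(x)\le4d^2$ for every $x$. In particular,
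\begin{equation}\label{eq:packing}
   \sum_{k=1}^N\I_{S_k}(f)\le4d^2,
   \qquad
   \sum_{j=1}^n|D_jf(x)|\le2d^2.
\end{equation}
\end{lemma}

This is the argument of \cite{NS}. Proofs of Lemmas \ref{lem:reverse} and \ref{lem:packing} are included in Appendix~\ref{app:standard}.

\begin{lemma}\label{lem:elementary}
Let $f:\Omega_n\to\R$ and $S\subset[n]$.
\begin{enumerate}
\item If $i\in S$ and $y$ is a random point whose restriction to $[n]\setminus S$ is uniform, then $\E|D_if(y)|\le\I_S(f)$.
\item If $U\cap S=\varnothing$ and $\E_Uf$ is the average of $f$ over the coordinates in $U$, then $\I_S(\E_Uf)\le\I_S(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ agrees with $y$ outside $S$, then $f(y)$ and $f(y^{\oplus i})$ are both within $\osc_Sf(x)$ of $f(x)$. Hence $|D_if(y)|\le\osc_Sf(x)$. Choosing the coordinates of $x$ in $S$ uniformly and independently of $y$ makes $x$ uniform, which gives (1). For (2), the triangle inequality gives $\osc_S\E_Uf\le\E_U\osc_Sf$ pointwise.
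\end{proof}

\section{The dense subcube inequality}\label{sec:subcubes}

Throughout this section, fix $0<\sigma\le1/2$ and put
\[
   \rho=1-\sigma,\qquad q=1+\frac1\rho\in(2,3],\qquad q'=\frac q{q-1}=2-\sigma.
\]
The choice of $q$ gives
\begin{equation}\label{eq:slack}
   (q-1)\rho^2=1-\sigma.
\end{equation}
For a weight $w:\Omega_n\to(0,1]$, define
\[
   J_\sigma(w)=\max_{\|F\|_2\le1}\E\bigl[w\,|T_\rho F|^q\bigr],
   \qquad
   r_j(x)=\left(1-\frac{w(x^{\oplus j})}{w(x)}\right)_+.
\]
Hypercontractivity gives $0<J_\sigma(w)\le1$. The numbers $r_j(x)$ form the relative one-sided gradient of $w$. If $w$ tends to the indicator of a set $A$ and $x\in A$, then $\sum_jr_j(x)^{2-\sigma}$ tends to Talagrand's boundary degree, the number of edges from $x$ to $A^c$.

\begin{theorem}[Dense subcube inequality]\label{thm:subcube}
Let $w:\Omega_n\to(0,1]$ and $K\ge1$, and suppose that
\begin{equation}\label{eq:boundary}
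   \sum_{j=1}^nr_j(x)^{2-\sigma}\le K\qquad\text{for every }x\in\Omega_n.
\end{equation}
Then there is a subcube $Q$ such that
\[
   \operatorname{codim}Q\le\frac1\sigma\left(\frac{36K}{\sigma^2}\right)^{2/\sigma}\log\frac1{J_\sigma(w)},
   \qquad
   \E[w\mid Q]\ge\frac18J_\sigma(w).
\]
\end{theorem}

The proof rests on two lemmas about a maximizer. Abbreviate $J=J_\sigma(w)$. By homogeneity,
\begin{equation}\label{eq:operator}
   \E\bigl[w\,|T_\rho\varphi|^q\bigr]\le J\|\varphi\|_2^q
   \qquad\text{for every }\varphi:\Omega_n\to\R.
\end{equation}
Since $|T_\rho F|\le T_\rho|F|$, we may choose a maximizer $F\ge0$ with $\|F\|_2=1$. Put
\[
   H=T_\rho F,\qquad b_j=\Inf_j(F).
\]
When a coordinate $j$ is under consideration, write $F=F_0+x_jF_1$, where $F_0$ and $F_1$ do not depend on $x_j$. Let $T'$ be the noise operator with parameter $\rho$ on the other coordinates. Then
\begin{equation}\label{eq:split}
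   H=T'F_0+\rho x_jT'F_1,
   \qquad
   \E\bigl[F_0^2+(1-\sigma)F_1^2\bigr]=1-\sigma b_j.
\end{equation}

\begin{lemma}[Gain from fixing a coordinate]\label{lem:gain}
For every $j$, one of the two restrictions $w_a=w|_{x_j=a}$, $a=\pm1$, satisfies
\[
   J_\sigma(w_a)\ge e^{\sigma b_j}J.
\]
\end{lemma}

\begin{proof}
Let $J^*=\max_aJ_\sigma(w_a)$ and let $a$ be a uniform sign. By \eqref{eq:split} and the bound \eqref{eq:operator} for the weights $w_a$,
\[
   J=\E_a\E\bigl[w_a\,|T'(F_0+a\rho F_1)|^q\bigr]
   \le J^*\,\E_a\|F_0+a\rho F_1\|_2^q.
\]
Minkowski's inequality with exponent $q/2\ge1$, followed by \eqref{eq:bonami} and \eqref{eq:slack}, gives
\[
\begin{aligned}
   \bigl(\E_a\|F_0+a\rho F_1\|_2^q\bigr)^{2/q}
   &\le\E\bigl(\E_a|F_0+a\rho F_1|^q\bigr)^{2/q}\\
   &\le\E\bigl[F_0^2+(1-\sigma)F_1^2\bigr]=1-\sigma b_j.
\end{aligned}
\]
Therefore $J\le J^*(1-\sigma b_j)^{q/2}\le J^*e^{-\sigma b_j}$.
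\end{proof}

\begin{lemma}[Influences of a maximizer]\label{lem:influences}
If \eqref{eq:boundary} holds, then
\[
   \sum_{j=1}^nb_j^{1-\sigma/2}\le\frac{9K}{\sigma^2}.
\]
\end{lemma}

\begin{proof}
Fix $j$ and let $\overline w=w-D_jw$, the average of $w$ over $x_j$. Then
\begin{equation}\label{eq:two-terms}
   J=\E[\overline w\,H^q]+\E[(D_jw)\,H^q].
\end{equation}

To estimate the first term, compare $F$ with the competitor
\[
   \widetilde F=\bigl(F_0^2+(1-\sigma)F_1^2\bigr)^{1/2},
\]
which does not depend on $x_j$. By \eqref{eq:split}, \eqref{eq:bonami} and \eqref{eq:slack},
\[
   \E_{x_j}H^q
   \le\bigl((T'F_0)^2+(1-\sigma)(T'F_1)^2\bigr)^{q/2}
   \le(T'\widetilde F)^q=(T_\rho\widetilde F)^q.
\]
The second inequality is Jensen's inequality for a norm on $\R^2$. Since $T_\rho\widetilde F$ does not depend on $x_j$, we may replace $\overline w$ by $w$ when integrating against it. Thus \eqref{eq:operator} gives
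\[
   \E[\overline w\,H^q]
   \le\E\bigl[w\,(T_\rho\widetilde F)^q\bigr]
   \le J(1-\sigma b_j)^{q/2}\le J(1-\sigma b_j).
\]
Together with \eqref{eq:two-terms}, this yields
\begin{equation}\label{eq:deficit}
   \sigma b_jJ\le\E[(D_jw)\,H^q].
\end{equation}

For the second term, count each edge in direction $j$ at the endpoint where $w$ is larger:
\[
   \E[(D_jw)\,H^q]
   =\frac12\,\E\Bigl[\bigl(w(x)-w(x^{\oplus j})\bigr)_+
      \bigl(H(x)^q-H(x^{\oplus j})^q\bigr)\Bigr].
\]
The first factor equals $w(x)r_j(x)$. By convexity, the second is at most $2qH(x)^{q-1}D_jH(x)$, and $D_jH=T_\rho D_jF$. Apply H\"older's inequality with exponents $q'$ and $q$ and weight $w$, and then apply \eqref{eq:operator} to $\varphi=D_jF$. We obtain
\[
\begin{aligned}
   \E[(D_jw)\,H^q]
   &\le q\,\E\bigl[w\,r_jH^{q-1}\,|T_\rho D_jF|\bigr]\\
   &\le q\,\bigl(\E[w\,r_j^{q'}H^q]\bigr)^{1/q'}\,J^{1/q}\sqrt{b_j}
   =qJ\,a_j^{1/q'}\sqrt{b_j},
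\end{aligned}
\]
where
\[
   a_j=\frac1J\,\E\bigl[wH^q\,r_j^{q'}\bigr].
\]
By \eqref{eq:deficit}, we have $\sqrt{b_j}\le(q/\sigma)a_j^{1/q'}$. Since $q\le3$ and $q'=2-\sigma\le2$,
\[
   b_j^{1-\sigma/2}\le\frac9{\sigma^2}\,a_j.
\]
Finally, $wH^q/J$ is a probability density, so \eqref{eq:boundary} gives $\sum_ja_j\le K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subcube}]
Put $\eta=(\sigma^2/(36K))^{2/\sigma}$. Suppose first that $b_j\le\eta$ for every $j$. By the Poincar\'e inequality and Lemma~\ref{lem:influences},
\[
   \|F-\E F\|_2^2\le\sum_jb_j
   \le\eta^{\sigma/2}\sum_jb_j^{1-\sigma/2}\le\frac14.
\]
Split $F$ as $\E F+(F-\E F)$ and use the triangle inequality in $L^q(w)$. Since $0\le\E F\le1$, the bound \eqref{eq:operator} gives
\[
   J^{1/q}\le(\E w)^{1/q}+\frac12J^{1/q}.
\]
Hence $\E w\ge2^{-q}J\ge J/8$.

Otherwise some $b_j$ exceeds $\eta$. By Lemma~\ref{lem:gain}, we can fix $x_j$ so that $J_\sigma$ is multiplied by at least $e^{\sigma\eta}$. The restricted weight still satisfies \eqref{eq:boundary}, so we can choose a maximizer for it and repeat. Because $J_\sigma$ never exceeds $1$, this step occurs at most $(\sigma\eta)^{-1}\log(1/J)$ times. We end on a subcube $Q$ where the first case applies, vacuously if no coordinates remain. There
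\[
   \E[w\mid Q]\ge\frac18J_\sigma(w|_Q)\ge\frac18J. \qedhere
\]
\end{proof}

\section{Proof of the influence inequality}\label{sec:main-proof}

We first apply Theorem~\ref{thm:subcube} to find a single coalition.

\begin{theorem}[Small influential coalitions]\label{thm:coalition}
Let $f:\Omega_n\to[-1,1]$ be nonconstant and of degree at most $d$, and put $v=\Var(f)$. For every $0<\sigma\le1/2$ there is $S\subset[n]$ such that
\begin{equation}\label{eq:coalition}
   |S|\le\frac1{v^2}\left(\frac{2d}\sigma\right)^{C/\sigma},
   \qquad
   \I_S(f)\ge\frac{v\,e^{-6\sigma d}}{2^{12}d^2}.
\end{equation}
\end{theorem}

\begin{proof}
Let $\rho$ and $q$ be as in Section~\ref{sec:subcubes}, and put $\delta=v/(4d^2)$.

\smallskip
\noindent\emph{Choice of a direction.}
By \eqref{eq:packing} and \eqref{eq:poincare},
\[
   \sum_i\E\bigl[(D_if)^2\1_{\{|D_if|<\delta\}}\bigr]
   \le2d^2\delta=\frac v2\le\frac12\sum_i\Inf_i(f).
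\]
Hence there is a coordinate $i$ for which $u=D_if$ is not identically zero and
\begin{equation}\label{eq:heavy}
   \E\bigl[u^2\1_{\{|u|\ge\delta\}}\bigr]\ge\frac12\|u\|_2^2.
\end{equation}
The function $u$ again takes values in $[-1,1]$ and has degree at most $d$.

\smallskip
\noindent\emph{The weight.}
Put $s=1/(64d)$ and $\beta=12\sigma d+10\le16d$, and define
\[
   g=\min\left\{1,\frac{2|u|}\delta\right\},\qquad
   G=P_sg,\qquad
   w=\exp\bigl(-\beta(1-2G)_+\bigr).
\]
Since $1-e^{-z}\le z$, the relative gradient of $w$ satisfies
\[
   r_j(x)\le2\beta\,|G(x)-G(x^{\oplus j})|\le64d\,|D_jG(x)|.
\]
We have $|D_jG|\le P_s|D_jg|\le(2/\delta)P_s|D_ju|$. So \eqref{eq:packing}, applied to $u$, gives $\sum_j|D_jG|\le4d^2/\delta=16d^4/v$. Lemma~\ref{lem:reverse} gives $\sum_j(D_jG)^2\le32d$. Therefore, at every point,
\[
   \sum_jr_j\le\frac{2^{10}d^5}v,
   \qquad
   \sum_jr_j^2\le2^{17}d^3.
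\]
By H\"older's inequality, $\sum_jr_j^{2-\sigma}\le(\sum_jr_j)^\sigma(\sum_jr_j^2)^{1-\sigma}$. Thus \eqref{eq:boundary} holds with
\begin{equation}\label{eq:K}
   K=2^{17}d^3\left(\frac{2^{10}d^5}v\right)^{\sigma}.
\end{equation}

\smallskip
\noindent\emph{A lower bound for $J_\sigma(w)$.}
Let $x$ be uniform and let $y$ be an $e^{-s}$-correlated copy of $x$. The degree bound gives
\[
   \E\bigl(u(x)-u(y)\bigr)^2=2\ip u{(I-P_s)u}\le2sd\,\|u\|_2^2=\frac1{32}\|u\|_2^2.
\]
Suppose that $|u(x)|\ge\delta$ and $G(x)<1/2$. Then, given $x$, the event $g(y)<1$ has probability more than $1/2$. On that event $|u(y)|<\delta/2\le|u(x)|/2$. Consequently $\E[(u(x)-u(y))^2\mid x]\ge u(x)^2/8$ at every such $x$, and so
\[
   \E\bigl[u^2\1_{\{|u|\ge\delta,\ G<1/2\}}\bigr]\le\frac14\|u\|_2^2.
\]
Subtracting this from \eqref{eq:heavy} and using $q\ge2$, we get
\[
   \|u\1_{\{G\ge1/2\}}\|_q\ge\|u\1_{\{G\ge1/2\}}\|_2\ge\frac12\|u\|_2.
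\]
Now test $J_\sigma(w)$ with $\varphi=T_\rho^{-1}u$. The degree bound gives $\|\varphi\|_2\le\rho^{-d}\|u\|_2$, and $w=1$ on $\{G\ge1/2\}$. Since $q\le3$ and $\rho\ge e^{-2\sigma}$,
\begin{equation}\label{eq:J-lower}
   J_\sigma(w)\ge\frac{\E[w|u|^q]}{\|\varphi\|_2^q}
   \ge\left(\frac{\rho^d}2\right)^q\ge\frac18e^{-6\sigma d}.
\end{equation}

\smallskip
\noindent\emph{The coalition.}
Let $Q$ be the subcube given by Theorem~\ref{thm:subcube}. Let $S$ consist of $i$ and the coordinates fixed by $Q$. By \eqref{eq:J-lower}, we have $\log(1/J_\sigma(w))\le6\sigma d+3\le6d$. Together with \eqref{eq:K}, this gives
\[
   |S|\le1+\frac{6d}\sigma\left(\frac{2^{10}d^5}v\right)^2
   \left(\frac{2^{23}d^3}{\sigma^2}\right)^{2/\sigma}
   \le\frac1{v^2}\left(\frac{2d}\sigma\right)^{C/\sigma}.
\]
We also have $\E[w\mid Q]\ge e^{-6\sigma d}/64$. If $G\le1/4$, then $w\le e^{-\beta/2}$, and otherwise $w\le1<4G$. Hence
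\[
   w\le e^{-\beta/2}+4G\le\frac{e^{-6\sigma d}}{128}+4G,
\]
and it follows that $\E[G\mid Q]\ge e^{-6\sigma d}/512$.

Finally, let $x$ be uniform on $Q$ and let $y$ be an $e^{-s}$-correlated copy of $x$. The restriction of $y$ to $[n]\setminus S$ is uniform. By Lemma~\ref{lem:elementary}(1) and the inequality $|u|\ge\delta g/2$,
\[
   \I_S(f)\ge\E|u(y)|\ge\frac\delta2\,\E g(y)=\frac\delta2\,\E[G\mid Q]
   \ge\frac{v\,e^{-6\sigma d}}{2^{12}d^2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take
\[
   \sigma=\frac12\sqrt{\frac{\log(2d)}d}\le\frac12.
\]
Then both $\sigma d$ and $\sigma^{-1}\log(2d/\sigma)$ are $O(\sqrt{d\log(2d)})$. By Theorem~\ref{thm:coalition}, there is a number $\Lambda=e^{C\sqrt{d\log(2d)}}$ with the following property. Every polynomial of degree at most $d$, with values in $[-1,1]$ and variance greater than $\varepsilon$, has a coalition of size at most $\Lambda/\varepsilon^2$ and influence at least $\varepsilon/\Lambda$.

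We choose disjoint sets $S_1,S_2,\dots$ in turn. Suppose that $S_1,\dots,S_k$ have been chosen, and let $U$ be their union, with $U=\varnothing$ at the start. The function $\E_Uf$ is a polynomial in the coordinates outside $U$. It takes values in $[-1,1]$, has degree at most $d$, and satisfies
\[
   \Var(\E_Uf)=\sum_{\substack{S\ne\varnothing\\ S\cap U=\varnothing}}\widehat f(S)^2.
\]
If this variance is at most $\varepsilon$, stop. Otherwise choose $S_{k+1}\subset[n]\setminus U$ with $|S_{k+1}|\le\Lambda/\varepsilon^2$ and $\I_{S_{k+1}}(\E_Uf)\ge\varepsilon/\Lambda$. By Lemma~\ref{lem:elementary}(2), we also have $\I_{S_{k+1}}(f)\ge\varepsilon/\Lambda$.

Lemma~\ref{lem:packing} allows at most $4d^2\Lambda/\varepsilon$ such sets. The process therefore stops with
\[
   |U|\le\frac{4d^2\Lambda^2}{\varepsilon^3},
\]
which proves \eqref{eq:hitting}.

For \eqref{eq:main}, assume that $v=\Var(f)>0$ and take $\varepsilon=v/2$. Then
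\[
   \sum_{i\in U}\Inf_i(f)\ge\sum_{S\cap U\ne\varnothing}\widehat f(S)^2\ge\frac v2.
\]
Hence some $i\in U$ has $\Inf_i(f)\ge v^4/(64d^2\Lambda^2)$.
\end{proof}

\section{Decision trees and quantum queries}\label{sec:consequences}

\subsection{A Talagrand-type bound on the degree}
For balanced Boolean functions, \eqref{eq:IXZ} gives $\deg f\gtrsim\log(1/M(f))$. Theorem~\ref{thm:main} gives nearly the square of this logarithm, for all bounded functions.

\begin{corollary}\label{cor:degree}
Let $f:\Omega_n\to[-1,1]$ be nonconstant, and suppose that $\lambda=\log(\Var(f)^8/M(f))$ is positive. Then
\[
   \deg f\gtrsim\frac{\lambda^2}{\log(e+\lambda)}.
\]
\end{corollary}

\begin{proof}
Put $d=\deg f$. Since $M(f)\ge\max_i\Inf_i(f)^2$, the bound \eqref{eq:main} gives $\lambda^2\lesssim d\log(2d)$. If $d\ge\lambda^2$, we are done. Otherwise $\log(2d)\lesssim\log(e+\lambda)$.
\end{proof}

\subsection{Approximation by decision trees}
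The passage from an influence bound to an algorithm follows Aaronson and Ambainis \cite{AA}.

\begin{corollary}\label{cor:tree}
Let $d\ge1$ and let $f:\Omega_n\to[-1,1]$ have degree at most $d$. For every $0<\varepsilon\le1$ there is a decision tree of depth at most
\[
   \varepsilon^{-5}e^{C\sqrt{d\log(2d)}},
\]
with real numbers at its leaves, whose output $\widetilde f$ satisfies $\E(f-\widetilde f)^2\le\varepsilon$.
\end{corollary}

\begin{proof}
As long as the current restriction of $f$ has variance greater than $\varepsilon/2$, query its most influential coordinate. Restrictions remain bounded and have degree at most $d$. By \eqref{eq:main}, each queried coordinate has influence at least
\[
   \tau=(\varepsilon/2)^4e^{-C\sqrt{d\log(2d)}}
\]
on the current restriction. Querying a coordinate lowers the expected total influence by exactly the influence of that coordinate. The total influence is nonnegative and is at most $d$ at the start, by \eqref{eq:poincare}. Hence the expected number of queries is at most $d/\tau$.

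Cut the tree at depth $\lfloor2d/(\tau\varepsilon)\rfloor$, and label each leaf by the conditional mean of $f$. By Markov's inequality, a path is cut with probability at most $\varepsilon/2$. The conditional variance is at most $1$ at a cut leaf and at most $\varepsilon/2$ at every other leaf. The mean-square error is therefore at most $\varepsilon$.
\end{proof}

\subsection{Classical simulation}
The acceptance probability of a quantum algorithm making $T$ queries is a polynomial of degree at most $2T$ with values in $[0,1]$ \cite{BBCMW}.

\begin{corollary}\label{cor:quantum}
Let a quantum algorithm make $T\ge1$ queries to $x\in\Omega_n$ and accept with probability $p(x)$. For every $0<\varepsilon\le1$, there is a deterministic classical algorithm that makes at most $\varepsilon^{-5}e^{C\sqrt{T\log(2T)}}$ queries and outputs $\widetilde p(x)$ with $\E(p-\widetilde p)^2\le\varepsilon$.

In particular, suppose that the quantum algorithm computes a function $\psi:\Omega_n\to\{0,1\}$ with error probability at most $1/10$ on a uniformly random input. Then a deterministic algorithm computes $\psi$ on at least three quarters of the inputs with $e^{C\sqrt{T\log(2T)}}$ queries.
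\end{corollary}

\begin{proof}
The first assertion is Corollary~\ref{cor:tree} with $d=2T$. For the second, take $\varepsilon=1/1600$ and round $\widetilde p$ to the nearer of $0$ and $1$. The probability of a wrong answer is at most
\[
   2\,\E|\widetilde p-\psi|\le2\left(\frac1{40}+\frac1{10}\right)=\frac14. \qedhere
\]
\end{proof}

Thus, under the uniform distribution, a classical lower bound of $n^{c}$ queries forces a quantum lower bound of order $\log^2n/\log\log n$. In particular, an algorithm with $O(\log n)$ quantum queries can be simulated on most inputs with $n^{o(1)}$ classical queries.

\section{Relation to random restrictions}\label{sec:restrictions}

The proof of \eqref{eq:DFKO} in \cite{DFKO} uses a random restriction to produce a large linear part, and then shows that the function must exceed its bound. The coefficients of this linear part are polynomials in the frozen coordinates. Controlling them by hypercontractivity costs $2^{O(d)}$, since they may be concentrated on rare events.

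Our argument works with such a rare event directly. The restriction is chosen by the maximizer in $J_\sigma$, and it fixes few coordinates. Hypercontractivity is used only at the small noise rate $\sigma$. This splits the loss into a factor $e^{O(\sigma d)}$ from inverting the noise and a factor $d^{O(1/\sigma)}$ from the size of the coalition.

The square root that results has a counterpart for Boolean functions. Ajtai and Linial \cite{AL} constructed nearly balanced Boolean functions for which
\[
   \I_S(f)\lesssim\frac{|S|\log^2n}n\qquad\text{for every }S\subset[n].
\]
Their total influence is $O(\log^2n)$, and yet $|S|/\I_S(f)\gtrsim n/\log^2n$ for every nonempty coalition. So a bound $I$ on the total influence cannot, by itself, give a coalition with $|S|/\I_S(f)=e^{o(\sqrt I)}$. These functions have large degree, so they do not show that Theorem~\ref{thm:coalition} is sharp. They suggest that further progress toward \eqref{eq:AA} will need coalitions that depend on the point $x$. The pointwise form of Lemma~\ref{lem:packing} allows such coalitions, but we do not know how to construct them.

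\appendix

\section{Standard analytic ingredients}\label{app:standard}

\begin{proof}[Proof of Lemma \ref{lem:reverse}]
Put $\rho=e^{-s}$. Let $\xi_1,\dots,\xi_n$ be independent signs with mean $\rho$, and set $\zeta_j=(\xi_j-\rho)/\sqrt{1-\rho^2}$. Checking on Walsh functions gives the identity of \cite[Lemma~2.1]{IVHV}:
\[
   D_jP_sg(x)=\frac\rho{\sqrt{1-\rho^2}}\,\E\bigl[\zeta_j\,g(x_1\xi_1,\dots,x_n\xi_n)\bigr].
\]
The variables $\zeta_j$ are orthonormal and $|g|\le1$. By Bessel's inequality,
\[
   \sum_j(D_jP_sg(x))^2\le\frac{\rho^2}{1-\rho^2}=\frac1{e^{2s}-1}\le\frac1{2s}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:packing}]
Fix $x$, and choose $B_k\subset S_k$ attaining $\osc_{S_k}f(x)$. Let $\mathcal K$ be the set of indices $k$ with $f(x^{\oplus B_k})\ge f(x)$. Flip each block $B_k$, $k\in\mathcal K$, independently with probability $z\in[0,1]$, and let $\phi(z)$ be the expected value of $f$ at the resulting point. The blocks are disjoint, so every Walsh function of degree at most $d$ involves at most $d$ of them. Hence $\phi$ is a polynomial of degree at most $d$, and $|\phi|\le1$ on $[0,1]$. Markov's inequality for polynomials on $[0,1]$ gives
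\[
   \sum_{k\in\mathcal K}\bigl(f(x^{\oplus B_k})-f(x)\bigr)=\phi'(0)\le2d^2.
\]
The same argument for $-f$ handles the remaining indices. Taking expectations gives the first inequality in \eqref{eq:packing}. Taking singletons, for which $\osc_{\{j\}}f=2|D_jf|$, gives the second.
\end{proof}

\end{document}
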